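\documentclass[reqno]{amsart}

\usepackage[hmargin=35mm,vmargin=35mm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Stable Classes on Moduli of Curves with Level Structure]{Stable Cohomology and Chow Rings of Moduli Spaces of Curves with Level Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the moduli space of curves of large genus with a full level structure. We show that its rational cohomology is independent of the level in a range of degrees that grows linearly with the genus, and that its stable rational Chow ring is independent of the level as well.
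\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability and Level Structures}

In \cite{Har}, Harer proved that the rational cohomology of the moduli space $M_{g}$ of smooth complex curves does not depend on $g$ in a range of degrees that is linear in $g$. Mumford conjectured in \cite{Mu} that the limit is the polynomial ring on the classes $\kappa_{i}$, and this was established by Madsen and Weiss in \cite{MW}.

For $\ell\geq2$, let $M_{g,n}(\ell)$ be the moduli space of smooth $n$-pointed curves $C$ of genus $g$ together with a symplectic basis of $H_{1}(C,\ZZ/\ell)$. The degree of this cover of $M_{g,n}$ grows very quickly with $g$, and it is natural to ask whether it carries new classes of small degree. Hain showed in \cite{Hai} that there are none in degree 1 for $g\geq3$, and Putman treated degree 2 in \cite{Pu1}. In higher degrees, Putman and Sam proved a finiteness theorem in \cite{PS}, which Miller and Wilson made effective for prime levels in \cite{MiW}. Finally, Putman proved in \cite{Pu2} that
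\begin{equation} \label{Putman}
H^{k}(M_{g},\QQ) \to H^{k}\big(M_{g}(\ell),\QQ\big)\quad\text{is an isomorphism for }g\geq2k^{2}+7k+2.
\end{equation}
This is the best general range that we know of.

\smallskip

Two questions remain. The first is whether \eqref{Putman} holds in a linear range, as Harer's theorem does. The second is whether it has a counterpart for algebraic cycles modulo rational equivalence. The Bloch--Beilinson conjectures suggest that it should, but topological arguments do not see homologically trivial cycles. In this paper we give an affirmative answer to the first question, and answer the second one for stable classes.

\subsection{The Results}

We begin with cohomology.
\begin{thm} \label{linear}
Let $\ell\geq2$ and $n,k\geq0$. Then the pullback map
\[
H^{k}(M_{g,n},\QQ) \to H^{k}\big(M_{g,n}(\ell),\QQ\big)
\]
is an isomorphism for $g\geq\frac{21}{2}k+7$.
\end{thm}
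This improves \eqref{Putman} for every $k\geq3$, and its proof does not use \eqref{Putman}. By \cite{MW}, the rational cohomology of $M_{g}(\ell)$ therefore agrees with $\QQ[\kappa_{1},\kappa_{2},\dots]$ in all degrees $k\leq\frac{2}{21}(g-7)$. We do not expect the constants to be optimal.

Throughout, Chow groups have rational coefficients. Let $M_{g}^{1}$ be the moduli space of smooth curves of genus $g\geq1$ with a point and a non-zero tangent vector at that point, and let $M_{g}^{1}(\ell)$ be its level $\ell$ cover. In Section \ref{Boundary} we construct ring homomorphisms
\begin{equation} \label{stabmap}
j^{*}:\CH^{*}\big(M_{g+m}^{1}(\ell)\big)\to\CH^{*}\big(M_{g}^{1}(\ell)\big),
\end{equation}
by specializing to curves that have a maximally degenerate tail of genus $m$. These are the algebraic versions of Harer's stabilization maps, and the inverse limit over $g$, taken in each codimension, is the \emph{stable Chow ring} of level $\ell$.
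\begin{thm} \label{Chow}
If $m>2(\ell+1)g$, then the image of \eqref{stabmap} lies in the subring $\CH^{*}(M_{g}^{1})$. Moreover, for every $k$ the pullback map
\[
\varprojlim_{g}\CH^{k}(M_{g}^{1})\to\varprojlim_{g}\CH^{k}\big(M_{g}^{1}(\ell)\big)
\]
is an isomorphism.
\end{thm}
The stable Chow ring is then also the same for every tower of intermediate covers, such as the moduli spaces of Prym curves or of spin curves of a given parity. We stress that Theorem \ref{Chow} is about classes that come from large genus. We do not prove that $\CH^{k}\big(M_{g}^{1}(\ell)\big)=\CH^{k}(M_{g}^{1})$ for any individual $g$.

The same argument gives a theorem of Manin--Drinfeld type for points that move in boundary strata of arbitrary dimension. Here $\Mb_{g,n}(\ell)$ is the normalization of $\Mb_{g,n}$ in $M_{g,n}(\ell)$.
\begin{thm} \label{points}
Let $x\in\Mb_{g+m,1}$ be obtained by attaching a maximally degenerate tail of genus $m>2(\ell+1)g$, carrying the marked point, to any smooth curve of genus $g\geq1$. Then all the points of $\Mb_{g+m,1}(\ell)$ over $x$ have the same class in $\CH_{0}\big(\Mb_{g+m,1}(\ell)\big)$.
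\end{thm}

In both settings we show that restriction from genus $g+m$ to genus $g$ is invariant under the whole group $\Sp_{2g+2m}(\ZZ/\ell)$. It is invariant under the symplectic group of the tail: This is clear in cohomology, while for cycles it holds because all the maximally degenerate curves with level structure are rationally equivalent. We then drag the $m$ handles of the tail around the curve of genus $g$. A class that transforms non-trivially under the motion of one handle can be changed, by a symmetry of the tail, into one that does so for many handles at once, and such a class restricts to 0. For Theorem \ref{linear} it remains to show that no class is lost under stabilization in a linear range.

\smallskip

For this last step we use the method of weights and coinvariants from \cite{CEF}, which was adapted to symplectic groups in \cite{MiW}. The idea that one obtains linear ranges by working with chains rather than with homology groups comes from \cite{GL}, and the use of the indecomposables of an algebra of chains comes from \cite{GKR} and \cite{RW}. Our result on maximally degenerate curves is an analogue of the theorem of Ma \cite{Ma} on 0-dimensional cusps of Shimura varieties, and the vanishing that we need for cycles is a relative form of the nilpotence theorem of Voevodsky \cite{Voe} and Voisin \cite{Voi}.

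\subsection{Structure of the Paper}

Section \ref{Groups} introduces the groups involved and proves the invariance criterion. Section \ref{Boundary} deals with the boundary of the moduli spaces and defines the maps \eqref{stabmap}. Theorems \ref{Chow} and \ref{points} are proved in Section \ref{ChowInv}, and Theorem \ref{linear} in Section \ref{LinRange}. Appendix \ref{IntTh} contains two lemmas from intersection theory, and Appendix \ref{Orbits} a lemma on orbits of symplectic groups.

\section{Symplectic Groups and Mapping Class Groups \label{Groups}}

This section collects the group theory that is common to all the proofs.

\subsection{Notation}

Let $H_{g}:=(\ZZ/\ell)^{2g}$ with its standard symplectic form $\langle\cdot,\cdot\rangle$, and set $S_{g}:=\Sp(H_{g})$. We write $\tau_{v}$ for the transvection $x \mapsto x+\langle v,x \rangle v$. Let $\Sigma_{g,n}^{1}$ be the oriented surface of genus $g$ with $n$ punctures and one boundary component, and let $\Mod_{g,n}^{1}$ be its mapping class group, fixing the boundary and the punctures pointwise. The action on the homology of the closed surface gives a surjection $\Mod_{g,n}^{1} \to S_{g}$, whose kernel we denote by $\Gamma_{g,n}^{1}$. The index $n$ is omitted when it is 0. We refer to \cite{FM} for the standard facts about these groups.

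\subsection{An Invariance Criterion}

Fix $g\geq0$ and $m\geq1$, and write $H_{g+m}=H_{g} \oplus H_{m}$, so that $S_{g} \times S_{m} \subseteq S_{g+m}$. Let $e_{1},f_{1},\dots,e_{m},f_{m}$ be the standard basis of $H_{m}$, and let $L$ be the span of the $e_{i}$'s. Then $L^{\perp}=H_{g} \oplus L$. We consider the subgroups
\[
Z \subseteq U \subseteq Q \subseteq S_{g+m},
\]
where $Q$ fixes $L$ pointwise, $U$ is the kernel of $Q\to\Sp(L^{\perp}/L)=S_{g}$, and $Z$ fixes $L^{\perp}$ pointwise. Then $Z \subseteq S_{m}$, and
\[
U/Z\simeq\Hom(H_{g},L) \simeq H_{g}^{m}.
\]
A character of $U/Z$ is thus a tuple $\chi=(\chi_{1},\dots,\chi_{m})$ of characters of $H_{g}$. The subgroup $\GL(L) \subseteq S_{m}$ normalizes $U$ and $Z$, and it acts on these tuples by column operations. For a complex representation $W$ of $S_{g+m}$, of any dimension, we denote by $W_{\chi}$ the $\chi$-eigenspace of $U/Z$ in $W^{Z}$.

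\begin{lem} \label{criterion}
Let $J$ be a linear map from $W$ to a vector space, and assume that
\begin{enumerate}
\item[(i)] $J\circ\gamma=J$ for every $\gamma \in S_{m}$, and
\item[(ii)] every non-trivial character of $U/Z$ has a $\GL(L)$-conjugate $\chi$ with $J(W_{\chi})=0$.
\end{enumerate}
Then $J\circ\gamma=J$ for every $\gamma \in S_{g+m}$.
\end{lem}

\begin{proof}
By (i), the map $J$ factors through the projection onto $W^{Z}$, and the set of characters $\chi$ with $J(W_{\chi})=0$ is stable under $\GL(L)$. By (ii), this set contains all the non-trivial characters. Hence $J$ is invariant under the group $K$ generated by $S_{m}$ and $U$.

The group $S_{g}$ normalizes $K$. Together, $S_{g}$ and $K$ generate a group containing $\tau_{v}$ for $v \in H_{g}$, for $v \in H_{m}$, and for $v=x+y$ with $x \in H_{g}$ and $y \in L$, because $\tau_{x+y}\tau_{x}^{-1} \in U$. These include the images of the Lickorish generators, so they generate $S_{g+m}$. Thus $K$ is normal in $S_{g+m}$. It contains $\tau_{e_{1}}$, which is conjugate to the image of each Lickorish generator, and so $K=S_{g+m}$. The lemma follows.
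\end{proof}

\subsection{Dragging the Handles} \label{drag}

Inside $\Sigma:=\Sigma_{g+m,n}^{1}$ we have the subsurface $\Sigma_{g,n}^{1}$, bounded by a curve $c$. Its complement, the \emph{tail}, has genus $m$. We cut the tail along disjoint curves $d_{0},\dots,d_{m}$ into two planar surfaces $Y_{1}$ and $Y_{2}$, where $Y_{1}$ is bounded by $c$ and the $d_{i}$'s, and $Y_{2}$ by $\partial\Sigma$ and the $d_{i}$'s. We do this so that $d_{i}$ has the class $e_{i}$ for $i\geq1$, and set
\[
\Sigma':=\Sigma_{g,n}^{1} \cup Y_{1}.
\]
This is a surface of genus $g$ with boundary components $d_{0},\dots,d_{m}$, whose homology maps onto $L^{\perp}$. Its mapping class group $\Mod(\Sigma')$ maps to $Q$, and the Dehn twist about any curve with class in $L$ maps to $Z$.

Capping off $d_{1},\dots,d_{m}$ with discs turns $\Sigma'$ into a copy of $\Sigma_{g,n}^{1}$. By the Birman exact sequence, the kernel $\Pi$ of $\Mod(\Sigma')\to\Mod_{g,n}^{1}$ is the fundamental group of the space of $m$ distinct ordered points in the interior of $\Sigma_{g,n}^{1}$, each with a unit tangent vector. Dragging the $i$th point along a loop $\gamma$ acts on $L^{\perp}$ by $x \mapsto x\pm\langle x,\gamma \rangle e_{i}$. Therefore $\Pi$ maps to $U$, and after fixing a sign in the identification of $U/Z$ with $H_{g}^{m}$, the resulting map
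\begin{equation} \label{push}
\Pi \to U/Z \simeq H_{g}^{m}
\end{equation}
records the homology classes of the loops traced by the $m$ points. In particular, it is surjective.

\section{The Moduli Spaces and their Boundaries \label{Boundary}}

In this section we compare the deepest points of the boundary, and construct the stabilization maps on Chow rings.

\subsection{Boundary Strata} \label{strata}

The image of a Dehn twist in $S_{g}$ has order dividing $\ell$. Hence the level $\ell$ cover extends to a finite \'{e}tale cover of the stack of twisted stable curves with stabilizers of order $\ell$ at all the nodes (see \cite{Ch}). It follows that $\Mb_{g,n}(\ell)$ is the coarse space of a smooth Deligne--Mumford stack, whose boundary has normal crossings. The normal bundle of the branch corresponding to a node has the class $-(\psi'+\psi'')/\ell$, where $\psi'$ and $\psi''$ are the cotangent classes at the two sides of that node. By \cite{Vi}, the rational Chow groups of varieties with quotient singularities are rings, with pullbacks along arbitrary morphisms, and they coincide with those of the corresponding smooth stacks. The Chow ring of a quotient by a finite group is the ring of invariants.

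We shall use the description of $\Mb_{g,n}(\ell)$ as a quotient of the augmented Teichm\"{u}ller space (see Chapters XV and XVI of \cite{ACG}). That space has a stratum $T(\nu)$ for each multicurve $\nu$, namely the product of the Teichm\"{u}ller spaces of the components of the complement of $\nu$, and $T(\nu')$ lies in the closure of $T(\nu)$ when $\nu\subseteq\nu'$. The map $T(\nu)\to\Mb_{g,n}(\ell)$ is equivariant for the mapping classes that preserve $\nu$, and the twists about the curves of $\nu$ act trivially on $T(\nu)$. It descends to an algebraic morphism on a finite cover of a product of moduli spaces. As $\Mb_{g,n}(\ell)$ is finite over $\Mb_{g,n}$, this morphism extends to the normalization of the product of the compactified moduli spaces in that cover. For example, the curve $c$ yields the gluing map
\begin{equation} \label{glue}
\Mb_{g,1}(\ell)\times\Mb_{m,2}(\ell)\to\Mb_{g+m,1}(\ell),
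\end{equation}
which is equivariant for $S_{g} \times S_{m}$.

\subsection{Maximally Degenerate Curves}

A stable curve is \emph{maximally degenerate} if the normalization of each of its components is a rational curve with three special points. We use the same term for the points of $\Mb_{m,2}(\ell)$ over such curves. They are the images of the strata $T(\nu)$ for which $\nu$ is a pants decomposition.

\begin{prop} \label{cusps}
Let $m\geq1$. Any two maximally degenerate points of $\Mb_{m,2}(\ell)$ are the ends of a finite sequence of such points with the following property: Each pair of consecutive points is the image, under a morphism from a smooth connected projective curve, of two points whose difference is torsion in the Jacobian.
\end{prop}

\begin{proof}
The graph of pants decompositions is connected (see \cite{HLS}). It thus suffices to treat two pants decompositions that contain a common multicurve $\nu$ with one curve less. All the components of the complement of $\nu$ are pairs of pants, except for one component $F$, which is a torus with one hole or a sphere with four holes.

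If $F$ is a torus with one hole, then its mapping class group acts on $H_{m}$ through $\operatorname{SL}_{2}(\ZZ/\ell)$. The map from $T(\nu)$ then induces a morphism on the modular curve $X(\ell)$, and our two points are images of cusps. The difference of two cusps is torsion by the theorem of Manin and Drinfeld \cite{Dr}.

If $F$ is a sphere with four holes, then its mapping class group is generated by twists about curves whose classes in $H_{m}$ are pairwise orthogonal. Its image in $S_{m}$ is therefore Abelian of exponent dividing $\ell$. Hence the map from $T(\nu)$ factors through the maximal Abelian cover of exponent $\ell$ of $M_{0,4}=\mathbb{P}^{1}\setminus\{0,1,\infty\}$. The completion of this cover is the Fermat curve $x^{\ell}+y^{\ell}=z^{\ell}$, and our two points are images of points with $xyz=0$. The difference of two such points is torsion by a theorem of Rohrlich \cite{Ro}. This finishes the proof.
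\end{proof}

\subsection{The Stabilization Maps}

Restricting \eqref{glue} to a maximally degenerate point $t$ of the second factor gives a morphism
\[
j:\Mb_{g,1}(\ell)\to\Mb_{g+m,1}(\ell).
\]
By Proposition \ref{cusps}, the pullback $j^{*}$ on Chow rings does not depend on $t$. Since $S_{m}$ permutes the possible points $t$, we get
\begin{equation} \label{tailinv}
j^{*}\circ\gamma^{*}=j^{*}\qquad\text{for all }\gamma \in S_{m}.
\end{equation}
The same holds after taking the product with any variety with quotient singularities.

The space $M_{g}^{1}(\ell)$ is a smooth quasi-projective variety. By the localization sequence, its Chow ring is the quotient of $\CH^{*}\big(\Mb_{g,1}(\ell)\big)$ by the multiples of the class $\psi$ and by the classes supported on the boundary. Consider the pullback along
\[
M_{g}^{1}(\ell)\to\Mb_{g,1}(\ell)\stackrel{j}{\to}\Mb_{g+m,1}(\ell).
\]
It kills $\psi$, as the marked point lies on the constant tail. The image of this morphism lies in one stratum, and the cotangent lines on both sides of every node are trivial on $M_{g}^{1}(\ell)$. Thus the pullback also kills the classes supported on the boundary, by Lemma \ref{bdzero}. Here we apply that lemma on a smooth alteration over which the morphism lifts to the stack; pulling back to an alteration is injective.

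We obtain the maps \eqref{stabmap}. They form an inverse system, because two maximally degenerate tails glue to another one. The same construction without level structure yields the maps for $M_{g}^{1}$, and the two systems are compatible.

\section{Invariance in the Chow Ring \label{ChowInv}}

We now extend \eqref{tailinv} from $S_{m}$ to the full symplectic group.

Let $B$ be a smooth connected quasi-projective variety, and let $\cC \to B$ be a family of smooth projective curves of genus $g\geq1$ with a level $\ell$ structure and a section $p$. We assume that the normal bundle of $p$ is trivial, and write $j_{B}:B\to\Mb_{g+m,1}(\ell)$ for the composition of the classifying map with $j$.

\begin{prop} \label{Chowinv}
Let $m>2(\ell+1)g$, and let $Y$ be the coarse space of a smooth Deligne--Mumford stack. Then the pullback
\[
J:=(j_{B}\times\operatorname{id})^{*}:\CH^{*}\big(\Mb_{g+m,1}(\ell) \times Y\big)\to\CH^{*}(B \times Y)
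\]
satisfies $J\circ\gamma^{*}=J$ for all $\gamma \in S_{g+m}$.
\end{prop}

\begin{proof}
The factor $Y$ is carried along unchanged in every step, and we omit it. We extend the scalars to $\CC$ and apply Lemma \ref{criterion} to $W=\CH^{*}\big(\Mb_{g+m,1}(\ell)\big)_{\CC}$. Condition (i) is \eqref{tailinv}.

For condition (ii), let $\chi$ be non-trivial, and set $N:=m-2g>2\ell g$. As the character group of $H_{g}$ is generated by $2g$ elements, column operations make the first $N$ entries of $\chi$ trivial. One of the other entries is then non-trivial, and multiplying each of the first $N$ entries by it, we may assume that
\begin{equation} \label{chiequal}
\chi_{1}=\dots=\chi_{N}\neq1.
\end{equation}
Given $\alpha \in W_{\chi}$, we must show that $J(\alpha)=0$. We view $\alpha$ as a class on the quotient $\Mb_{g+m,1}(\ell)/Z$.

Let $P$ be the base change to $B$ of the forgetful morphism from the stack of stable curves with points $p,q_{1},\dots,q_{m}$ to that of curves with the single point $p$. Then $P$ is smooth, and it has a birational morphism to the fiber power $\cC^{m}$ over $B$. This is an isomorphism on the open set $P^{\circ}$ where all the points are distinct, and the complement of $P^{\circ}$ has normal crossings. Placing the $q_{i}$'s on a fixed maximally degenerate rational tail at $p$ defines a section $s:B \to P$.

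We use the surfaces of Section \ref{drag}, with $n=0$ and with a puncture in place of $\partial\Sigma$. Let $\nu$ consist of $d_{0},\dots,d_{m}$ and a pants decomposition of $Y_{2}$. Let $\nu'$ be obtained from $\nu$ by adding $c$ and the pants decomposition of $Y_{1}$ that corresponds to $s$. Then $T(\nu)$ is the Teichm\"{u}ller space of $\Sigma'$, and the map from $T(\nu')$ induces $j$. As twists about curves with class in $L$ lie in $Z$, we obtain a homomorphism to $Q/Z$ from the mapping class group of genus $g$ with $m+1$ punctures. The cover of $M_{g,m+1}$ defined by its kernel lies over $M_{g,1}(\ell)$, and its base change to $B$ is a $U/Z$-torsor over $P^{\circ}$. The monodromy around a boundary divisor of $P$ is a twist about a curve with class in $L$, so this torsor extends to an \'{e}tale $U/Z$-torsor $\widetilde{P} \to P$. By Section \ref{strata}, the stratum $T(\nu)$ yields a $U/Z$-equivariant morphism
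\[
\Phi:\widetilde{P}\to\Mb_{g+m,1}(\ell)/Z,
\]
and $T(\nu')$ yields a lift $\tilde{s}:B\to\widetilde{P}$ of $s$ such that $\Phi\circ\tilde{s}$ is $j_{B}$ modulo $Z$.

Let $\widetilde{\cC}\to\cC$ be the $H_{g}$-torsor obtained by pulling back multiplication by $\ell$ on the Jacobian along the Abel--Jacobi map based at $p$, and let $\tilde{p}$ be its section given by the origin. By \eqref{push}, the torsor $\widetilde{P}$ and the pullback of $\widetilde{\cC}^{m}$ have the same monodromy on the fibers of $P \to B$. Both are trivial along $s$, so they are isomorphic. We get an equivariant birational morphism $\pi:\widetilde{P}\to\widetilde{\cC}^{m}$ with $\pi\circ\tilde{s}=(\tilde{p},\dots,\tilde{p})$.

Now restrict $\Phi^{*}\alpha$ to the preimage of $P^{\circ}$, extend the result to $\widetilde{\cC}^{m}$, and project onto the $\chi$-eigenspace. For the resulting class $\beta$, the difference $\Phi^{*}\alpha-\pi^{*}\beta$ is supported on the boundary of $\widetilde{P}$. The cotangent lines at all the nodes are trivial along $\tilde{s}$, so Lemma \ref{bdzero} gives
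\[
J(\alpha)=\tilde{s}^{*}\Phi^{*}\alpha=(\tilde{p},\dots,\tilde{p})^{*}\beta.
\]

Set $\cD:=\widetilde{\cC}/\ker\chi_{1}$. This is a cyclic \'{e}tale cover of $\cC$ of degree at most $\ell$, with connected fibers of genus at most $\ell g$. If we restrict the last $2g$ variables of $\beta$ to $\tilde{p}$, then by \eqref{chiequal} we obtain the pullback of a class $\beta'$ on $\cD^{N}$, which transforms by $\chi_{1}$ in each variable. Choose $h \in H_{g}$ with $\chi_{1}(h)\neq1$. Let $a$ be the image of $\tilde{p}$ in $\cD$, and let $b$ be its translate by $h$. Then the pushforward to $B$ of
\[
\beta'\cdot\prod_{i=1}^{N}\operatorname{pr}_{i}^{*}\big([a]-[b]\big)
\]
is $\big(1-\chi_{1}(h)\big)^{N}J(\alpha)$. But $a$ and $b$ are disjoint sections with trivial normal bundles and $N>2\ell g$, so the product vanishes by Lemma \ref{nilp}. Hence $J(\alpha)=0$, which finishes the proof.
\end{proof}

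Take $B=M_{g}^{1}(\ell)$, with $Y$ a point. Proposition \ref{Chowinv} shows that the image of a class under \eqref{stabmap} is also the image of its average over $S_{g+m}$. This average comes from $M_{g+m}^{1}$, so the image comes from $M_{g}^{1}$. In particular, every term of a compatible sequence of classes of level $\ell$ lies in the subring $\CH^{*}(M_{g}^{1})$, and Theorem \ref{Chow} follows.

Next, take $B$ to be a point and $Y=\Mb_{g+m,1}(\ell)$, and apply Proposition \ref{Chowinv} to the class of the diagonal. We find that the point $j_{B}(B)$ is rationally equivalent to all of its translates under $S_{g+m}$, which is the assertion of Theorem \ref{points}.

\section{The Linear Range \label{LinRange}}

In this section we prove Theorem \ref{linear}. We fix the number $n$ of punctures, and work with the groups $\Gamma_{g,n}^{1}$.

\subsection{Invariance in Cohomology}

The analogue of Proposition \ref{Chowinv} is as follows.
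\begin{prop} \label{cohinv}
If $m>2k$, then the image of $H_{k}(\Gamma_{g,n}^{1},\QQ)$ in $H_{k}(\Gamma_{g+m,n}^{1},\QQ)$ is fixed pointwise by $S_{g+m}$.
\end{prop}

\begin{proof}
By duality, it is enough to verify the conditions of Lemma \ref{criterion} for the restriction map $J$ from $W=H^{k}(\Gamma_{g+m,n}^{1},\CC)$ to $H^{k}(\Gamma_{g,n}^{1},\CC)$. Condition (i) holds because the mapping class group of the tail surjects onto $S_{m}$ and commutes with $\Gamma_{g,n}^{1}$. For (ii), we use column operations to make all the entries of a non-trivial character $\chi$ non-trivial.

Let $\Lambda\subseteq\Lambda'$ be the preimages of $Z$ and $U$ in $\Mod(\Sigma')$, so that $\Lambda'/\Lambda=U/Z$ by \eqref{push}. The space $W^{Z}$ is the cohomology of the preimage of $Z$ in $\Mod_{g+m,n}^{1}$, and $\Lambda$ contains $\Gamma_{g,n}^{1}$. Hence the restriction of $J$ to $W_{\chi}$ factors through the $\chi$-eigenspace of $H^{k}(\Lambda,\CC)$, which is $H^{k}(\Lambda',\chi^{-1})$. As $\Pi$ is normal in $\Lambda'$, the Hochschild--Serre spectral sequence reduces us to showing that
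\[
H^{i}(\Pi,\chi^{-1})=0\qquad\text{for }i<m/2.
\]

Let $F$ be the interior of $\Sigma_{g,n}^{1}$. The group $\Pi$ is the fundamental group of an aspherical torus bundle over the configuration space $\operatorname{Conf}_{m}(F) \subseteq F^{m}$. By \eqref{push}, the character $\chi^{-1}$ comes from a local system $\mathcal{L}=\mathcal{L}_{1}\boxtimes\dots\boxtimes\mathcal{L}_{m}$ on $F^{m}$, in which every $\mathcal{L}_{i}$ is non-trivial of rank 1. It therefore suffices to prove the vanishing for $\operatorname{Conf}_{m}(F)$ with coefficients in $\mathcal{L}$.

By \cite{To}, the $q$th direct image of the constant sheaf under $\operatorname{Conf}_{m}(F) \to F^{m}$ is a sum of constant sheaves on the diagonals associated with partitions of $\{1,\dots,m\}$ into $m-q$ blocks. At least $m-2q$ of these blocks are singletons. Since $H^{0}(F,\mathcal{L}_{i})=0$, the K\"{u}nneth formula shows that the term $E_{2}^{p,q}$ of the Leray spectral sequence vanishes unless $p \geq m-2q$. For the remaining terms we have $2(p+q) \geq m$, as required.
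\end{proof}

\subsection{The Algebra of Chains}

Consider the category of sequences $V=(V_{g})_{g\geq0}$, where $V_{g}$ is a $\QQ[S_{g}]$-module, with the tensor product
\[
(V \otimes V')_{g}:=\bigoplus_{a+b=g}\operatorname{Ind}_{S_{a} \times S_{b}}^{S_{g}}(V_{a}\otimes_{\QQ}V'_{b}).
\]
This category is semi-simple. We call $g$ the \emph{genus}, and write $\QQ$ for the unit object, which lives in genus 0. All the complexes below lie in non-negative homological degrees, and all the tensor products over algebras are derived, using the bar construction. Let $A$ be the algebra for which $A_{g}$ is the trivial representation $\QQ$ for every $g$.

Let $G_{g}$ stand for one of the three sequences of groups $\Mod_{g}^{1}$, $\Mod_{g,n}^{1}$, and $S_{g}$. In each case we have surjections $G_{g} \to S_{g}$, and associative homomorphisms $G_{a}\times\Mod_{b}^{1} \to G_{a+b}$, given by the boundary connected sum or by the orthogonal sum. With $E(G_{g})$ denoting the normalized bar resolution of $\QQ$, we set
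\[
X(G)_{g}:=\QQ[S_{g}]\otimes_{G_{g}}E(G_{g}).
\]
Its homology is the rational homology of the kernel of $G_{g} \to S_{g}$. The shuffle product makes $R:=X(\Mod^{1})$ into a differential graded algebra with $R_{0}=\QQ$ and $H_{0}(R)=A$, and it makes $X(G)$ into a right $R$-module. The module $X(S)$ is quasi-isomorphic to $A$.

For a right $R$-module $X$ we write $\overline{X}:=X\otimes_{R}\QQ$. Any left $R$-module $X'$ is filtered by genus, and $R_{>0}$ acts by zero on the quotients. Hence
\begin{equation} \label{filt}
X\otimes_{R}X'\text{ has a filtration, finite in each genus, with quotients }\overline{X} \otimes X'_{h}\text{ for }h\geq0.
\end{equation}

\begin{lem} \label{cells}
For each of the three sequences $G$, we have $H_{d}\big(\overline{X(G)}\big)_{g}=0$ if $g>2d+1$.
\end{lem}

\begin{proof}
Let $K(G)_{g}$ be the augmented chain complex of the space of destabilizations from \cite{RWW}, graded so that its term in degree $d$ is $\QQ[G_{g}/G_{g-d}]$ for $0 \leq d \leq g$. Each face map is right multiplication by a braid that permutes the last $d$ handles, followed by the projection onto $G_{g}/G_{g-d+1}$. For mapping class groups, the simplices of this space are ordered systems of disjoint tethered tori, and it is $\frac{g-3}{2}$-connected (see \cite{HV} and Section 5.6 of \cite{RWW}). For $S_{g}$, they are sequences of mutually orthogonal hyperbolic pairs in $H_{g}$, and the space is $\frac{g-4}{2}$-connected by \cite{MK}, as the ring $\ZZ/\ell$ is semi-local. In all three cases $H_{d}\big(K(G)_{g}\big)=0$ for $g>2d+1$, and the same is then true for the complex
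\[
N(G)_{g}:=\QQ[S_{g}]\otimes_{G_{g}}\big(E(G_{g})\otimes_{\QQ}K(G)_{g}\big).
\]

The face maps commute with adding handles on the left. Thus the shuffle product makes $N:=N(\Mod^{1})$ into a left $R$-module, and it defines a map
\begin{equation} \label{basech}
X(G)\otimes_{R}N \to N(G).
\end{equation}
We filter both sides by the degree in $K$. By Shapiro's lemma, the $d$th quotient of $N$ is quasi-isomorphic to the free module $R\otimes\QQ[S_{d}]$, and that of $N(G)$ to $X(G)\otimes\QQ[S_{d}]$, compatibly with \eqref{basech}. So \eqref{basech} is a quasi-isomorphism. Since $N_{0}=\QQ$, we obtain an exact triangle
\[
X(G)\otimes_{R}N_{>0} \to N(G)\to\overline{X(G)}.
\]

We now argue by induction on $g$. If $H_{d}\big(\overline{X(G)}\big)_{g}\neq0$ and $g>2d+1$, then the first term of the triangle has homology in degree $d-1$ and genus $g$. By \eqref{filt}, there are $h\geq1$ and $d_{1}+d_{2}=d-1$ such that $H_{d_{1}}\big(\overline{X(G)}\big)_{g-h}$ and $H_{d_{2}}(N)_{h}$ are both non-zero. Then $g\leq(2d_{1}+1)+(2d_{2}+1)=2d$, a contradiction. The lemma follows.
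\end{proof}

We say that a complex $V$ is \emph{small} if $H_{d}(V)_{g}=0$ for $g>\frac{7}{2}d$. Extensions and tensor products of small complexes are small.

Let $I$ be the kernel of $R \to A$, which is an $R$-bimodule. We start from $X^{0}:=X(G)$ for $G_{g}=\Mod_{g,n}^{1}$, and define
\[
X^{s+1}:=X^{s}\otimes_{R}I\qquad\text{and}\qquad Y^{s}:=X^{s}\otimes_{R}A.
\]
These fit into exact triangles of right $R$-modules
\begin{equation} \label{tower}
X^{s+1} \to X^{s} \to Y^{s}.
\end{equation}
Their purpose is to break $X^{0}$ into complexes of modules over the much simpler algebra $A$.

\begin{lem} \label{free}
The homology of $X^{s}$ vanishes in degrees smaller than $s$. The module $Y^{s}$ is quasi-isomorphic to a complex of right $A$-modules whose term in degree $d$ is $V_{d} \otimes A$, with $V_{d}$ supported in genus at most $\frac{7}{2}d$.
\end{lem}

\begin{proof}
The first assertion holds because $H_{0}(I)=0$.

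We claim that $\overline{I}$ is small. It is acyclic in genus 0. In genus $g>0$, the triangle $\overline{I}\to\QQ\to\overline{A}$ gives $H_{d}(\overline{I})_{g}=H_{d+1}(\overline{A})_{g}$, which vanishes for $g>2d+3$ by Lemma \ref{cells}. This suffices when $d\geq2$. For $d=0$ we have $H_{0}(\overline{I})=0$. For $d=1$, the group $H_{1}(\overline{I})_{g}$ is a quotient of $H_{1}(I)_{g}=H_{1}(\Gamma_{g}^{1},\QQ)$, which vanishes for $g\geq3$ by Hain's theorem \cite{Hai}. This gives the claim.

The complex $\overline{X^{0}}$ is also small: Its homology in degree 0 is $\QQ$, because $H_{0}(X^{0})=A$, and in degrees $d\geq1$ we apply Lemma \ref{cells}. As $\overline{X^{s+1}}=X^{s}\otimes_{R}\overline{I}$, it follows from \eqref{filt} and induction that $\overline{X^{s}}$ is small for every $s$.

Finally, $Y^{s}$ is a complex of right $A$-modules. Since $A_{0}=\QQ$ and our category is semi-simple, it has a minimal free resolution. The generators $V_{d}$ of this resolution in degree $d$ are given by $H_{d}(Y^{s}\otimes_{A}\QQ)=H_{d}(\overline{X^{s}})$, which yields the second assertion.
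\end{proof}

\subsection{Coinvariants}

We now fix $k$, and set $a:=\lfloor\frac{7}{2}k\rfloor$. For a right $R$-module $X$ and $r\geq0$, we denote by $C_{r}(X)$ the coinvariants of $X_{a+r}$ under the subgroup $S_{r}$ that acts on the last $r$ handles. The functor $C_{r}$ is exact. Right multiplication by the base point in $R_{1}$ defines a natural map
\[
\sigma:C_{r}(X) \to C_{r+1}(X).
\]
On the homology of $X^{0}$, it is induced by the inclusion of $\Gamma_{a+r,n}^{1}$ in $\Gamma_{a+r+1,n}^{1}$.

\begin{prop} \label{inj}
For every $r\geq0$, each non-zero subrepresentation of $H_{k}(\Gamma_{a+r,n}^{1},\QQ)$ has non-zero coinvariants under $S_{r}$. If $r\geq7k+7$, then the map
\[
\sigma:H_{k}(\Gamma_{a+r,n}^{1},\QQ)_{S_{r}} \to H_{k}(\Gamma_{a+r+1,n}^{1},\QQ)_{S_{r+1}}
\]
is injective.
\end{prop}

\begin{proof}
By \eqref{tower} and Lemma \ref{free}, the representation $H_{k}(X^{0})_{a+r}$ has a finite filtration by subquotients of sums of representations of the form
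\[
\operatorname{Ind}_{S_{b} \times S_{a+r-b}}^{S_{a+r}}(V\otimes_{\QQ}\QQ),\qquad b \leq a.
\]
These are generated by vectors that are fixed by $S_{r}$. By semi-simplicity, each of their irreducible constituents contains such a vector, and the first assertion follows.

For the second one, it is enough to show that the cone of $\sigma$ on $X^{0}$ has no homology in degree $k+1$. This is true for $X^{k+2}$ by Lemma \ref{free}, so by \eqref{tower} we only need to prove it for each $Y^{s}$.

In genus $g$, the free module $\QQ[S_{b}] \otimes A$ has the set of symplectic embeddings of $H_{b}$ into $H_{g}$ as a basis. By Lemma \ref{orbits}, the map $\sigma$ on this module is always injective, and it is bijective when $r\geq2b$. The same then holds for $V \otimes A$ if $V$ is supported in genus at most $b$, since this is a direct summand of a sum of such modules. Therefore $\sigma$ is injective on every term of the complex from Lemma \ref{free}, and its cone is quasi-isomorphic to its cokernel. This cokernel vanishes in degree $k+1$ as soon as $r\geq2\cdot\frac{7}{2}(k+1)$, which finishes the proof.
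\end{proof}

We can now prove Theorem \ref{linear}. Let $g\geq\frac{21}{2}k+7$, so that $r:=g-a$ is at least $7k+7$. Let $V$ be the sum of the non-trivial isotypic components of $H_{k}(\Gamma_{g,n}^{1},\QQ)$ under $S_{g}$. By Proposition \ref{cohinv}, stabilizing $2k+1$ times maps $V$ equivariantly into a trivial representation, hence to 0. By the second part of Proposition \ref{inj} we get $V_{S_{r}}=0$, and by the first part $V=0$. Thus $S_{g}$ acts trivially on $H^{i}(\Gamma_{g,n}^{1},\QQ)$ for $i=k$, and likewise for all $i \leq k$.

The group $\Gamma_{g,n}^{1}$ is a central extension by $\ZZ$ of the orbifold fundamental group of $M_{g,n+1}(\ell)$. The Gysin sequence
\[
H^{i-2}\big(M_{g,n+1}(\ell),\QQ\big) \to H^{i}\big(M_{g,n+1}(\ell),\QQ\big) \to H^{i}(\Gamma_{g,n}^{1},\QQ)
\]
is equivariant, and shows by induction on $i$ that $S_{g}$ acts trivially on the middle term for $i \leq k$. The same holds for $M_{g}(\ell)$, whose cohomology injects into that of $M_{g,1}(\ell)$ because $\psi$ has degree $2g-2\neq0$ on the fibers. In each case the invariants of $S_{g}$ form the cohomology of the moduli space without level structure, and Theorem \ref{linear} is established.

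\appendix

\section{Two Vanishing Results for Cycles \label{IntTh}}

The first result is a consequence of the excess intersection formula.
\begin{lem} \label{bdzero}
Let $f:\mathcal{B}\to\mathcal{X}$ be a morphism of smooth Deligne--Mumford stacks, whose image lies in one stratum of a divisor $D\subseteq\mathcal{X}$ with normal crossings. Assume that on a finite \'{e}tale cover of $\mathcal{B}$ that separates the branches of $D$, the normal bundle of each branch has first Chern class 0. Then $f^{*}$ kills every class that is supported on $D$.
\end{lem}

\begin{proof}
Such a class is the pushforward of a class $\delta$ on the normalization $\widetilde{D}$ of $D$. The stack $\widetilde{D}$ is smooth, and it is finite and unramified over $\mathcal{X}$, with a normal line bundle $\mathcal{N}$. As the image of $f$ lies in one stratum, the fiber product $\mathcal{B}\times_{\mathcal{X}}\widetilde{D}$ is finite and \'{e}tale over $\mathcal{B}$. By the excess intersection formula for regular local embeddings (see \cite{Vi}), the pullback of our class is the pushforward of $c_{1}(\mathcal{N})\cdot\delta$ from this fiber product. This vanishes by our assumption.
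\end{proof}

The second one is the form of the nilpotence theorem of \cite{Voe} and \cite{Voi} that was used in Section \ref{ChowInv}.
\begin{lem} \label{nilp}
Let $\cD \to B$ be a family of smooth connected projective curves of genus $h$ over a smooth quasi-projective variety, and let $a$ and $b$ be disjoint sections with trivial normal bundles. If $N>2h$, then $\prod_{i=1}^{N}\operatorname{pr}_{i}^{*}\big([a]-[b]\big)=0$ in the Chow ring of the fiber power $\cD^{N}$.
\end{lem}

\begin{proof}
The class $z:=[a]-[b]$ restricts to 0 on $a$ and on $b$, so that $z^{2}=0$. Hence our product, multiplied by $N!$, is the $N$th power of the divisor $\sum_{i}\operatorname{pr}_{i}^{*}z$.

This divisor descends to the relative symmetric power $\Sym^{N}\cD$, which is a projective bundle over $\Pic^{N}(\cD/B)$. We view the latter as an Abelian scheme with origin $Na$. Our divisor is algebraically trivial on the fibers over $B$. It is thus the pullback of a class $x\in\CH^{1}\big(\Pic^{N}(\cD/B)\big)$ with the same property, and $x$ restricts to $N \cdot a^{*}z=0$ on the origin. It follows that $[2]^{*}x=2x$, and so $[2]^{*}x^{N}=2^{N}x^{N}$. By the theorem of Deninger and Murre \cite{DM}, the eigenvalues of $[2]^{*}$ on the Chow ring of an Abelian scheme of relative dimension $h$ over $B$ are of the form $2^{i}$ with $0 \leq i\leq2h$. Therefore $x^{N}=0$, and the lemma follows.
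\end{proof}

\section{Orbits of Symplectic Embeddings \label{Orbits}}

We finish with the version of Witt's theorem on which Proposition \ref{inj} relies. A \emph{hyperbolic pair} is a pair of vectors $(x,y)$ with $\langle x,y \rangle=1$.

\begin{lem} \label{orbits}
Let $O_{r}$ be the set of $S_{r}$-orbits of symplectic embeddings of $H_{b}$ into $H_{a} \oplus H_{r}$. The natural map $O_{r} \to O_{r+1}$ is injective for all $r$, and surjective for $r\geq2b$.
\end{lem}

\begin{proof}
Every vector of $H_{r+1}$ is a multiple of a unimodular one, so it can be moved into the first hyperbolic plane. By induction, any $2b \leq r$ vectors can be moved into $H_{r}$. Applying this to the projections to $H_{r+1}$ of the images of a basis of $H_{b}$ gives the surjectivity.

For the injectivity, we claim that for any submodule $K \subseteq H_{r+1}$, the group generated by the $\tau_{v}$'s with $v \in K$ is transitive on the hyperbolic pairs in $K$. By the Chinese remainder theorem we may assume that $\ell$ is a prime power. If $\langle u,u' \rangle$ is a unit, then a power of $\tau_{u'-u}$ takes $u$ to $u'$. Given two hyperbolic pairs $(x,y)$ and $(x',y')$ in $K$, one of the vectors $y$, $y'$, and $y+y'$ has a unit pairing with both $x$ and $x'$. We can thus move $x$ to $x'$ in two steps, and assume that $x=x'$. If $\langle y,y' \rangle$ is a unit, then we move $y$ to $y'$ in one step, and otherwise we do so in two steps through $y+x$. The transvections used here fix $x$, and the claim follows.

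Now let $\varphi$ and $\varphi'$ be embeddings into $H_{a} \oplus H_{r}$ such that $\gamma\varphi=\varphi'$ for some $\gamma \in S_{r+1}$. Let $K$ be the set of vectors of $H_{r+1}$ that are orthogonal to the image of $\varphi$. It contains the last standard hyperbolic pair $(e,f)$, as well as $\gamma^{-1}(e,f)$. By the claim, there is an element $\delta \in S_{r+1}$ with $\delta\varphi=\varphi$ that takes the former pair to the latter. Then $\gamma\delta$ lies in $S_{r}$ and takes $\varphi$ to $\varphi'$, as required.
\end{proof}

\end{document}
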